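\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\begin{document}

\title{A Higman Embedding Theorem for Elementary Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finitely generated group embeds in a finitely presented elementary amenable group if and only if it is elementary amenable and recursively presented. More precisely, every recursively presented group $G$ embeds in a finitely presented group having a finite subnormal series in which each factor is abelian, locally finite, or a section of a direct sum of copies of $G$. The group is built from Houghton's group and a billiard path in a quadrant, and the series comes from the strata at infinity of this picture. As an application, we obtain one finitely presented elementary amenable group containing all countable abelian groups and all countable locally finite groups.

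\begin{description}
\item[Keywords:] Higman embedding; elementary amenable group; finitely presented group; Houghton group; counter machine; wreath product

\item[AMS 2020 Mathematics Subject Classification:] 20F05; 20F10; 20E22; 43A07
\end{description}
\end{abstract}

\section{Introduction}

Higman's embedding theorem \cite{Hig} identifies the finitely generated subgroups of finitely presented groups as the finitely generated recursively presented groups. It raises the question of which properties of a group can be retained by the finitely presented group that receives it. The standard proofs use HNN extensions and amalgamated products, and these create nonabelian free subgroups. The question is therefore particularly difficult for solvable groups and for elementary amenable groups \cite{Chou}, the groups obtained from finite and abelian groups by taking subgroups, quotients, extensions and directed unions.

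Baumslag \cite{Bau} and Remeslennikov \cite{Rem} embedded every finitely generated metabelian group in a finitely presented metabelian group, and Thomson \cite{Tho} proved the corresponding result for solvable linear groups. Kharlampovich \cite{Kha} showed that finitely presented solvable groups can simulate counter machines. We refer to \cite{KS} for a survey of embedding problems of this kind. Finitely presented overgroups without nonabelian free subgroups have also been found for certain torsion groups by Grigorchuk \cite{Gri} and by Olshanskii and Sapir \cite{OS}. To our knowledge, it has remained open whether every recursively presented elementary amenable group, or even every recursively presented solvable group, lies in a finitely presented elementary amenable group.

In this paper, we answer this question affirmatively. Given any recursively presented group $G$, we construct a finitely presented group $\Pi\supset G$ that is obtained by finitely many extensions from abelian groups, locally finite groups, and sections of direct sums of copies of $G$ (Theorem 2). The generators of a suitable overgroup of $G$ are placed along the two edges of a quadrant. A billiard path, driven by a counter machine, carries group elements from one edge to the other and enforces the relations one at a time. Far from the corner at most one edge is visible, and only virtually abelian groups appear there.

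Several ingredients have close antecedents. Removing strata at infinity one after another is the usual way to obtain composition series of Wiener--Hopf and Toeplitz algebras \cite{MR,Sheu}, and Bieri and Sach \cite{BS} use it for groups of piecewise isometries of lattices. Counter machines with a bouncing head appear in the countable subshifts of Salo and T\"orm\"a \cite{ST}. Our use of Houghton's group to reduce commutation relations to finitely many follows Cornulier's treatment of wreath products \cite{Cor}. Our projections are an abstract form of the symmetric groups attached to multisections in \cite{Nek}, and Proposition 6 adapts the proof that $K_2$ is central in the Steinberg group \cite{Mil}.

On the other hand, our groups contain infinite alternating groups. So we do not settle whether a recursively presented solvable group always embeds in a finitely presented \emph{solvable} group.

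\section{Notations}

We write $\mathbb{N}=\{0,1,2,\dots\}$ and $[a,b]=aba^{-1}b^{-1}$, so that
\begin{equation}
[a,bc]=[a,b]\,b[a,c]b^{-1}. \label{comm}
\end{equation}
The center of a group $K$ is $Z(K)$, and a \emph{section} of $K$ is a quotient of a subgroup of $K$. We denote by $\mathrm{Sym}_0(X)$ the group of finitely supported permutations of a set $X$, and put $K\wr\mathrm{Sym}_0(X)=(\bigoplus_XK)\rtimes\mathrm{Sym}_0(X)$.

A group is \emph{recursively presented} if it has a finite or infinite sequence of generators for which the words equal to $1$ form a recursively enumerable set.

For a group $G$, let $\mathcal{E}(G)$ be the class of groups having a finite subnormal series in which each factor is abelian, locally finite, or a section of $\bigoplus_{\mathbb{N}}G$. This class is closed under subgroups, quotients, extensions, and the operation $K\mapsto\bigoplus_{\mathbb{N}}K$. Hence if $K\in\mathcal{E}(G)$, then $\mathcal{E}(K)\subset\mathcal{E}(G)$, and $K\wr\mathrm{Sym}_0(X)\in\mathcal{E}(G)$ for every countable $X$.

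Let $\Omega$ be the disjoint union of three copies of $\mathbb{N}$. Houghton's group $H$ consists of the permutations of $\Omega$ that are eventually translations on each copy. It is finitely presented \cite{Bro}, it contains $S:=\mathrm{Sym}_0(\Omega)$, and $H/S\cong\mathbb{Z}^2$. The pointwise stabilizer $H_I$ of a finite set $I\subset\Omega$ is isomorphic to $H$, so it is finitely generated. We fix three points of $\Omega$ and call them $1,2,3$.

From now on, $G$ is a fixed recursively presented group.

\section{An overgroup generated by two finite groups}

Our construction will recover a given group only up to a central extension. So we first enlarge $G$ to make central extensions harmless, using devices from \cite{NN} and \cite{BDH}.

For a group $K$, let $\mathsf{M}(K)$ be the group of functions $\mathbb{Z}\to K$ that equal $1$ near $-\infty$ and are constant near $+\infty$, extended by the infinite cyclic group generated by the left shift $\mu$. We identify $K$ with the functions supported at $0$. For $x\in K$, let $\psi(x)$ be the function equal to $x$ at the positive integers and to $1$ elsewhere. Then $K$ commutes with $\psi(K)$, and
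\[
x=[\mu,\psi(x)]\qquad(x\in K).
\]
The group $\mathsf{M}(K)$ is generated by $\mu$ and $\psi(K)$, and it belongs to $\mathcal{E}(K)$. It is recursively presented if $K$ is, since deciding whether a word is trivial involves only finitely many words in $K$.

\textbf{Proposition 1}. There is a finitely generated recursively presented group $G_2\in\mathcal{E}(G)$ containing $G$ such that every central extension of $G_2$ splits over $G$.

Proof. Let $x_0,x_1,\dots$ be the given generators of $G$, repeated if there are finitely many. Define $\phi:\mathbb{Z}\to\mathsf{M}(G)$ by $\phi(2^{2n})=\mu$ and $\phi(2^{2n+1})=\psi(x_n)$ for $n\in\mathbb{N}$, and $\phi=1$ elsewhere. Let $G_0\subset\mathsf{M}(G)^{\mathbb{Z}}\rtimes\mathbb{Z}$ be generated by $\phi$ and $\mathbb{Z}$.

Two different translates of the set of powers of $2$ meet in at most one point. So the translates of $\phi$ commute modulo finitely supported functions, and $G_0\in\mathcal{E}(G)$. For the same reason, the function supported at $0$ with value $x_n=[\mu,\psi(x_n)]$ is the commutator of two translates of $\phi$. Thus $G\subset G_0$. A product of translates of $\phi^{\pm1}$ is trivial exactly when each translate has exponent sum zero and the product is trivial at the finitely many points where two of the translated sets meet. Hence $G_0$ is recursively presented.

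Put $G_1=\mathsf{M}(G_0)$ and $G_2=\mathsf{M}(G_1)$, and let $\mu,\psi$ now refer to $\mathsf{M}(G_1)$. In a central extension of $G_2$, denote lifts by tildes. For $g\in G$, the map $x\mapsto[\widetilde{\psi(g)},\tilde{x}]$ is a homomorphism from $G_1$ to the center, so it is trivial on $[G_1,G_1]\supset G$. By (\ref{comm}), the lift $g\mapsto[\tilde{\mu},\widetilde{\psi(g)}]$ is therefore a homomorphism on $G$. $\square$

Let $G_3=\mathsf{M}(G_2)$, and choose generators $g_0,\dots,g_m$ of $G_3$ with $m\geq2$ and $g_0=g_1=1$. Let $\Sigma$ be the symmetric group of $\{0,\dots,m\}$. Inside $G_3\wr\Sigma$, put $d=(g_0,\dots,g_m)$ and
\[
F_1=\Sigma,\qquad F_2=d\Sigma d^{-1},\qquad W=\langle F_1,F_2\rangle .
\]
Let $F=F_1\ast F_2$ be the abstract free product, let $R$ be the kernel of $F\to W$, and let $\rho=(0\,1)\in F_1$. Clearly $W\in\mathcal{E}(G)$, and the words representing elements of $R$ form a recursively enumerable set.

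\textbf{Proposition 2}. (a) The group $W$ is the normal closure of $\rho$, and $[W,W]$ contains a copy of $G_2$.

(b) For $k=1,2$ there is a finite subset $\mathcal{R}_k$ of the free product $F_k\ast\langle\eta\rangle$ such that the quotient by the normal closure of $\mathcal{R}_k$ is virtually abelian, and every element of $\mathcal{R}_k$ becomes trivial in $W$ when $\eta$ is replaced by any conjugate of $\rho$.

Proof. (a) In $W$, the element $\rho=d\rho d^{-1}$ is a transposition of both $F_1$ and $F_2$, which gives the first claim. The element $[d,(0\,i)]$ has coordinates $g_i^{-1}$ at $0$, $g_i$ at $i$, and $1$ elsewhere. Conjugating by $\Sigma$ and multiplying, we find elements of $W\cap G_3^{m+1}$ supported on $\{0,1\}$, and others supported on $\{0,2\}$, with any prescribed coordinate at $0$. Their commutators generate the copy of $[G_3,G_3]\supset G_2$ at the coordinate $0$.

(b) The intersection $M$ of the kernels of all homomorphisms $F_k\ast\langle\eta\rangle\to\Sigma$ has finite index, so it is finitely generated. Let $\mathcal{R}_k$ consist of the commutators of its generators. A conjugate $\rho'$ of $\rho$ in $G_3\wr\Sigma$ is a transposition $(i\,j)$ multiplied by an element with coordinates $g$ at $i$, $g^{-1}$ at $j$, and $1$ elsewhere. So $\langle F_1,\rho'\rangle\subset\langle g\rangle\wr\Sigma$, and $M$ is mapped into the abelian group $\langle g\rangle^{m+1}$. For $F_2$, apply this to $d^{-1}\rho'd$. $\square$

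\section{A billiard path in the quadrant}

Put $\ell_1=(0,1)$ and $\ell_2=(1,0)$, and let $L_k=\mathbb{N}\ell_k$ be the two edges of the quadrant $\mathbb{N}^2\subset\mathbb{Z}^2$. We call the lines $x+y=n$ \emph{rows}.

Let $r_1,r_2,\dots$ be an effective list of all words over $F_1\sqcup F_2$ that represent elements of $R$. Form an infinite string by writing $r_1$ from right to left, then a symbol $\#$, then $r_2$ from right to left, then $\#$, and so on. Two-counter machines simulate Turing machines \cite{Min}. So there is a deterministic machine with finitely many states and two counters which, started with both counters at zero, prints this string. Its instructions are to increase a counter, to decrease a positive counter, to test a counter for zero, and to print a symbol.

Let $1\leq a\leq5$ and let $n$ be a positive multiple of $a$. An \emph{$a$-sweep} from $(n,0)$ consists of $n/a$ steps $(-a,a+1)$, and ends at $(0,n(a+1)/a)$. Symmetrically, an $a$-sweep from $(0,n)$ uses the step $(a+1,-a)$. We store the counters as the exponents of $3$ and $5$ in $n$, and carry out the instructions as follows.

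\begin{itemize}
\item The first counter is increased by sweeps with $a=1,2$, and decreased by a $3$-sweep.
\item The second counter is increased by sweeps with $a=1,1,4$, and decreased by sweeps with $a=5,3$.
\item Both counters are tested by counting the steps of a $1$-sweep modulo $15$.
\item A symbol is printed at the end of one or two $1$-sweeps, chosen so that symbols from $F_k$ are printed on $L_k$ and $\#$ is printed on $L_1$.
\end{itemize}

Thus each sweep has one of finitely many \emph{modes} $\kappa$. The mode determines the step $v_\kappa$ and the symbol, if any, printed at the end. The mode and the number of steps modulo $15$ determine the next mode. We obtain a path $z_0=(0,0)$, $z_1=(1,0)$, $z_2,z_3,\dots$, where the first sweep starts at $z_1$. The point $z_n$ lies on the row $x+y=n$.

To each $v=(x,y)\in\mathbb{Z}^2$ we attach the \emph{letter}
\[
\omega(v)=(\operatorname{sgn}x,\ \operatorname{sgn}y,\ \lambda(v)).
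\]
Here $\lambda(v)$ is blank outside $\mathbb{N}^2$. At a point of $\mathbb{N}^2$ off the path, it is \emph{left} or \emph{right} according as $x$ is smaller or larger than the first coordinate of the path point on the same row. At $z_0$ and $z_1$ it takes two special values. At a point reached by the $c$-th step of a sweep of mode $\kappa$, it is $(\kappa,c\bmod15)$.

Let $\mathcal{A}$ be the finite set of letters that occur. A letter tells us whether its point lies on $L_1$, on $L_2$, or on the path, and we apply these terms to the letter itself. A path letter $\alpha$ determines the step $\delta(\alpha)$ to the next path point, and the value of $\lambda$ there. It also determines the element $f(\alpha)$ of $F_1$ or $F_2$ printed at its point, where $f(\alpha)=1$ if none is printed. We call $\alpha$ \emph{marked} if $\#$ is printed at its point or if $\alpha=\omega(z_0)$. Marked letters lie on $L_1$. Put
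\[
b_n=f(\omega(z_{n-1}))\cdots f(\omega(z_0))\in F .
\]
By construction,
\begin{equation}
\{b_n:\omega(z_n)\text{ is marked}\}=\{1,\ r_1,\ r_2r_1,\ r_3r_2r_1,\dots\}. \label{marked}
\end{equation}

We sort the letters by \emph{rank}. The letter $\omega(z_0)$ has rank $0$. The other path letters have rank $1$ if they have a zero sign, and rank $2$ otherwise. Letters off the path have rank $3$ if they have a zero sign, and rank $4$ otherwise.

Let $D=\{-10,\dots,10\}^2$. Let $\mathcal{P}$ be the finite set of \emph{patterns} of $\omega$, that is, the maps $D\to\mathcal{A}$ of the form $v'\mapsto\omega(v+v')$ with $v\in\mathbb{Z}^2$. A family of sets $A(v)\subset\mathcal{A}$, $v\in\mathbb{Z}^2$, is called \emph{consistent} if for every $v$ and every $\beta\in A(v)$ there is $\pi\in\mathcal{P}$ with
\[
\pi(0)=\beta\qquad\text{and}\qquad\pi(v')\in A(v+v')\ \text{ for all }v'\in D .
\]

\textbf{Proposition 3}. Let $(A(v))$ be a consistent family with $A(0)=\{\alpha\}$, in which no letter of smaller rank than $\alpha$ occurs. Then every $A(v)$ is a singleton $\{\omega_\alpha(v)\}$, and the following hold.

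(a) The set $\{v:\omega_\alpha(v)=\alpha\}$ is a subgroup of $\mathbb{Z}^2$.

(b) The set of $v$ for which $\omega_\alpha(v)$ lies on $L_k$ is empty, $\mathbb{N}\ell_k$, or $\mathbb{Z}\ell_k$.

(c) Every point carrying a path letter is joined to $0$ by a chain of such points, in which neighbors have the form $v$ and $v+\delta(\omega_\alpha(v))$.

(d) If $\alpha$ has rank $0$, then $\omega_\alpha=\omega$.

Proof. By consistency, all $A(v)$ are nonempty. Say that a property holds at $v$ if every letter of $A(v)$ has it. Consistency allows us to apply any rule, valid throughout $\omega$, that deduces a property at $v$ from properties at points of $v+D$. We use the following rules.

\begin{itemize}
\item \emph{Signs.} The first sign agrees at vertical neighbors. Horizontally, $0$ or $+$ is followed by $+$, and $0$ or $-$ is preceded by $-$, and neighboring nonzero signs agree. The symmetric statements hold for the second sign. A negative sign forces $\lambda$ to be blank.
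\item \emph{Path.} A path letter determines the next path point and its value of $\lambda$. If $\lambda(v)=(\kappa,c)$, then $v-v_\kappa$ is on the path, and if its signs are $(+,+)$, then $\lambda(v-v_\kappa)=(\kappa,c-1)$.
\item \emph{Rows.} Suppose that $v$ and $v'=v+(1,-1)$ have no negative sign. If $v$ is on the path or right, then $v'$ is right. If $v'$ is on the path or left, then $v$ is left.
\item \emph{Sides.} If $v,v'$ are horizontal or vertical neighbors with no negative sign and $v+D$ contains no path point, then $\lambda(v)=\lambda(v')$.
\end{itemize}

For the last rule, note that the differences between the first coordinates of $v,v'$ and those of the path points on their rows differ by at most $6$. If they have opposite signs, the path meets $v+D$.

Suppose that $\alpha$ has rank $0$. The first three rules, applied in order, reproduce $\omega$.

Suppose that $\alpha$ has rank $1$ or $3$, say with first sign $0$, the other case being symmetric. The first sign at $(x,y)$ is then $\operatorname{sgn}x$. On the line $x=0$ the second sign is never $0$, since rank $0$ is excluded. So the second sign is constant on this line, and hence on $\mathbb{Z}^2$. In rank $3$ there are no path letters, so $\lambda$ is constant on the points with no negative sign, and $\alpha$ occurs exactly on the line $x=0$.

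In rank $1$ we have $\alpha\neq\omega(z_1)$, because that letter occurs only next to the origin. So its last entry is a pair $(\kappa,c)$. The points $n\delta(\alpha)$ and $-nv_\kappa$ with $n\geq1$ have signs $(+,+)$, and the path rule determines their letters. Together with $0$, they give one path point on each row. The row rule determines the rest, and $\alpha$ occurs only at $0$.

Suppose that $\alpha=(+,+,(\kappa,c))$ has rank $2$. All path letters that occur have signs $(+,+)$, so the letter at $nv_\kappa$ is $(+,+,(\kappa,c+n))$ for all $n\in\mathbb{Z}$. Both coordinates of $v_\kappa$ are nonzero, so the signs are $(+,+)$ everywhere. The row rule determines the rest, and $\alpha$ occurs exactly on $15\mathbb{Z}v_\kappa$.

Finally, in rank $4$ there are no zero signs and no path letters, so the signs and $\lambda$ are constant. Assertions (a)--(d) can be read off in each case. $\square$

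\section{Projections over Houghton's group}

Consider a group $\Pi$ with a homomorphism $H\to\Pi$, which we suppress in the notation. Suppose that $\Pi$ is generated by $H$ and finitely many further elements $g$, each given with a finite set $I(g)\subset\Omega$. We call $\Pi$ \emph{local} if these generators satisfy

\begin{itemize}
\item[(L1)] $g$ commutes with $H_{I(g)}$;
\item[(L2)] $g$ commutes with $hg'h^{-1}$ whenever $h\in H$ and $I(g)\cap hI(g')=\emptyset$.
\end{itemize}

These conditions amount to finitely many relations. Indeed $H_{I(g)}$ is finitely generated, and the elements $h$ in (L2) form a single double coset $H_{I(g)}hH_{I(g')}$. Quotients of local groups are local.

Let $\Delta$ be the subgroup generated by $S$ and the $H$-conjugates of the further generators. It is normal, and $\Pi/\Delta$ is abelian. An element of $\Delta$ is \emph{supported on} a finite set $I$ if it commutes with $H_I$. Every element of $\Delta$ is supported on some finite set.

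\textbf{Proposition 4}. (a) Elements of $\Delta$ supported on disjoint sets commute.

(b) An element of $\Delta$ commuting with $S$ lies in $Z(\Delta)$.

(c) The group $\Delta/Z(\Delta)$ has trivial center.

Proof. (a) For a finite set $I$, let $\Delta_I$ be generated by the permutations of $I$ and the elements $hgh^{-1}$ with $hI(g)\subset I$. By (L1) and (L2), $\Delta_I$ and $\Delta_J$ commute when $I\cap J=\emptyset$. Let $x,x'$ be supported on disjoint sets $I,J$, and choose $I'\supset I$ and $J'\supset J$ with $x\in\Delta_{I'}$ and $x'\in\Delta_{J'}$. Conjugation by $H_I$ fixes $x$, so we may move $I'\setminus I$ away from $J$. Then we may move $J'\setminus J$ away from $I'$ by $H_J$. Now $I'\cap J'=\emptyset$.

(b) If such an element is supported on $I$, it is also supported on $sI$ for every $s\in S$. Apply (a).

(c) If $x$ is central modulo $Z(\Delta)$, then $s\mapsto[x,s]$ is a homomorphism $S\to Z(\Delta)$. It kills a transposition far from the support of $x$, so it is trivial. Apply (b). $\square$

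We call $\Pi$ \emph{reduced} if $Z(\Delta)=1$. Thus $\Pi/Z(\Delta)$ is always reduced.

A \emph{projection} is a homomorphism $e:S\to\Delta$ such that $he(s)h^{-1}=e(hsh^{-1})$ for all $h\in H$. The example to keep in mind is a group acting on $\Omega\times Y$, where $e(s)$ applies $s$ to the first coordinate over a fixed subset of $Y$.

The element $e(s)$ is supported on the support of $s$. By the presentation of $S$ in terms of transpositions, an element $\tau$ supported on $\{1,2\}$ is the value $e((1\,2))$ of a projection exactly when
\[
\tau_{12}=\tau_{21},\qquad\tau_{12}^2=1,\qquad\tau_{12}\tau_{23}\tau_{12}=\tau_{13},
\]
where $\tau_{h(1)h(2)}=h\tau h^{-1}$. We write $\mathbf{0}$ for the trivial projection and $\mathbf{1}$ for $s\mapsto s$.

Projections are \emph{orthogonal}, written $e\perp e'$, if their images commute. The pointwise product of finitely many mutually orthogonal projections is a projection, which we write as their sum. Since $s$ and $e(s)$ act in the same way on $e(S)$ by conjugation, the formula $\bar{e}(s)=e(s)^{-1}s$ defines a projection with $\bar{e}\perp e$ and $e+\bar{e}=\mathbf{1}$. We write $e\leq e'$ if $e\perp\overline{e'}$. In this case
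\begin{equation}
e'(s)\,e(s')\,e'(s)^{-1}=e(ss's^{-1})\qquad(s,s'\in S). \label{below}
\end{equation}
The following facts are immediate from the definitions. Each term of a sum lies below the sum. A projection orthogonal to all terms of a sum is orthogonal to the sum. If a sum equals $\mathbf{1}$, then a projection orthogonal to all terms but one lies below the remaining term.

\textbf{Proposition 5}. (a) If $e\leq e'$ and $x\in\Delta$ commutes with $e'(S)$, then $x$ commutes with $e(S)$. In particular, $e\leq e'\perp e''$ implies $e\perp e''$.

(b) If $\Pi$ is reduced, then $e\perp e$ implies $e=\mathbf{0}$, and $e\leq e'\leq e$ implies $e=e'$.

Proof. (a) Every element of $S$ can be written as $ss's^{-1}$ with $s'$ supported away from $x$. Use (\ref{below}) and Proposition 4(a).

(b) In the first case $e(s)$, and in the second case $e(s)^{-1}e'(s)$, commutes with both $e(S)$ and $\bar{e}(S)$. Hence it commutes with $S$, and it is trivial by Proposition 4(b). $\square$

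A \emph{unit} is an element $u\in\Delta$ supported on $\{1\}$. We write $u_{h(1)}=huh^{-1}$, and $u_I=\prod_{i\in I}u_i$ for finite $I$. Units act on projections by
\[
(u\cdot e)(s)=u_I\,e(s)\,u_I^{-1},
\]
where $I$ is any finite set containing the support of $s$. This action preserves $\mathbf{1}$, orthogonality, sums and the relation $\leq$.

We say that $u$ is \emph{trivial on} $e$ if it commutes with $e(S)$. This is equivalent to the single relation $[u,e((1\,2))]=1$, and it implies $u\cdot e=e$. If $u$ is trivial on $e$, then it is trivial on every projection below $e$, and $wuw^{-1}$ is trivial on $w\cdot e$ for every unit $w$. We write ``$u\equiv u'$ on $e$'' if $u^{-1}u'$ is trivial on $e$.

Let $U$ be a group of units and $p$ a projection. The elements of $U$ that are trivial on $p$ form a normal subgroup $U_p$ of the stabilizer $U^p$ of $p$. We call $U^p/U_p$ the \emph{germ group} of $p$.

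\textbf{Proposition 6}. Let $\Pi$ be reduced. Suppose that $\Delta$ is generated by the elements $u_i$ with $u\in U$ and the groups $e(S)$ with $e$ in a set $\mathcal{F}$ of projections. Let $p\neq\mathbf{0}$ be a projection with germ group $K$ such that, for all $w\in U$ and $e\in\mathcal{F}$,

(i) $w\cdot p=p$ or $w\cdot p\perp p$;

(ii) $w\cdot p\leq e$ or $w\cdot p\perp e$.

\noindent If $N$ is the normal closure of $p(S)$ in $\Pi$, then $N/Z(N)$ is a section of $K\wr\mathrm{Sym}_0(X)$ for a countable set $X$.

Proof. The group $K$ acts freely from the right on $Y=\Omega\times U/U_p$. Let $X$ be the set of orbits. For $y=(i,wU_p)\in Y$ and $o\in\Omega\setminus\{i\}$, put
\[
\sigma_o(y)=w_i\,p((i\,o))\,w_i^{-1}.
\]
Let $\mathbb{F}$ be the free group on the symbols $u_j$ and $e(s)$, where $u\in U$, $j\in\Omega$, $e\in\mathcal{F}\cup\{p\}$ and $s\in S$. Let $g\mapsto\hat{g}$ be the natural map of $\mathbb{F}$ onto $\Delta$.

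We let $\mathbb{F}$ act on $Y$ as follows. The symbol $u_j$ sends $(j,wU_p)$ to $(j,uwU_p)$ and fixes all other points. The symbol $e(s)$ sends $(i,wU_p)$ to $(s(i),wU_p)$ if $w\cdot p\leq e$, and fixes it otherwise. This action commutes with that of $K$. We claim that for each $g\in\mathbb{F}$ and $y\in Y$,
\begin{equation}
\hat{g}\,\sigma_o(y)\,\hat{g}^{-1}=\sigma_o(gy)\quad\text{for all but finitely many }o. \label{conj}
\end{equation}

It suffices to check this for the symbols. For $u_j$ it follows from Proposition 4(a). For $e(s)$, let $I$ consist of $i$ and the support of $s$, and take $o\notin I$. Then
\[
\sigma_o(y)=w_I\,p((i\,o))\,w_I^{-1}\qquad\text{and}\qquad w_I^{-1}e(s)w_I=(w^{-1}\cdot e)(s).
\]
If $w\cdot p\leq e$, the claim follows from (\ref{below}). Otherwise $p\perp w^{-1}\cdot e$ by (i) or (ii), and $e(s)$ commutes with $\sigma_o(y)$. This proves (\ref{conj}).

Since $H$ normalizes $p(S)$, the group $N$ is the image of the normal closure $\mathbb{F}_p$ of the symbols $p(s)$. By (i) and Proposition 5(b), we have $w\cdot p\leq p$ only for $w\in U^p$. So each symbol $p(s)$ moves points in only finitely many $K$-orbits, and the same is true of every element of $\mathbb{F}_p$. Thus $\mathbb{F}_p$ acts through a subgroup of $K\wr\mathrm{Sym}_0(X)$.

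If $g$ acts trivially on $Y$, then by (\ref{conj}) the element $\hat{g}$ commutes with
\[
p((i\,j))=p((j\,o))\,p((i\,o))\,p((j\,o))
\]
for all $i\neq j$. The same applies to all conjugates of $g$, so $\hat{g}$ centralizes $N$. Hence $N/Z(N)$ is a quotient of the permutation group induced by $\mathbb{F}_p$. $\square$

\section{A finitely presented group and its composition series}

We now define a local group $\Pi$. Besides $H$, its generators are units $t_1,t_2,\zeta$ and $\xi_f$ for $f\in F_1\sqcup F_2$, all with $I(g)=\{1\}$, and elements $\tau_\pi$ for $\pi\in\mathcal{P}$, with $I(\tau_\pi)=\{1,2\}$. For $v=(x,y)$ and a unit $u$, we put
\[
t^v=t_1^xt_2^y,\qquad u^{(v)}=t^{-v}ut^v .
\]
We impose the relations of $H$, the relations (L1) and (L2), and the following, in which $\alpha$ ranges over $\mathcal{A}$ and $k$ over $\{1,2\}$.

\begin{itemize}
\item[(R1)] $t_1t_2=t_2t_1$, and $f\mapsto\xi_f$ is a homomorphism on each $F_k$.

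\item[(R2)] The elements $\tau_\pi$ define mutually orthogonal projections $e_\pi$ with sum $\mathbf{1}$. With $e_\alpha:=\sum_{\pi(0)=\alpha}e_\pi$, we have
\[
t^{-v}\cdot e_\alpha=\sum_{\pi(v)=\alpha}e_\pi\quad(v\in D),\qquad\xi_f\cdot e_\alpha=\zeta\cdot e_\alpha=e_\alpha .
\]

\item[(R3)] Let $f\in F_k$. If $\alpha$ lies on $L_k$, then $\xi_f^{(\ell_k)}\equiv\xi_f$ on $e_\alpha$. Otherwise $\xi_f\equiv1$ on $e_\alpha$.

\item[(R4)] If $\alpha$ is a path letter, then $\zeta^{(\delta(\alpha))}\equiv\xi_{f(\alpha)}\,\zeta\,\xi_{f(\alpha)}^{-1}$ on $e_\alpha$. Otherwise $\zeta\equiv1$ on $e_\alpha$. If $\alpha$ is marked, then also $\zeta\equiv\xi_\rho$ on $e_\alpha$.

\item[(R5)] If $\alpha$ is a path letter on $L_k$, then each element of $\mathcal{R}_k$, evaluated at $f\mapsto\xi_f$ and $\eta\mapsto\zeta$, is trivial on $e_\alpha$.

\item[(R6)] Put $e_\ast=e_{\omega(z_0)}$, and $\theta_f=\xi_f\,(\xi_f^{(-\ell_k)})^{-1}$ for $f\in F_k$. Then $f\mapsto\theta_f$ is a homomorphism on $F_k$, and we have $\theta_f\equiv\xi_f$ on $e_\ast$ and $\theta_f\equiv1$ on $\overline{e_\ast}$.
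\end{itemize}

Equality of two projections is one relation. Orthogonality amounts to finitely many, since $H$ has finitely many orbits on pairs of transpositions. So $\Pi$ is finitely presented. We denote by $\xi,\theta:F\to\Pi$ the homomorphisms given by (R1) and (R6).

The group $\Pi$ acts on $\Omega\times\mathbb{Z}^2\times W$. Let $H$ act on the first coordinate. Let $e_\pi(s)$ apply $s$ to the first coordinate of $(i,v,\gamma)$ if the pattern of $\omega$ at $v$ is $\pi$, and fix the point otherwise. The units move only points with first coordinate $1$. On these, $t^v$ translates $\mathbb{Z}^2$ by $v$, while $\xi_f$ and $\zeta$ act by
\[
(1,v,\gamma)\mapsto(1,v,\varphi(v)\gamma)
\]
for a function $\varphi:\mathbb{Z}^2\to W$. For $\xi_f$ with $f\in F_k$, this function is $f$ on $L_k$ and $1$ elsewhere. For $\zeta$, it is the image of $b_n\rho b_n^{-1}$ at $z_n$, and $1$ off the path.

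Passing from $u$ to $u^{(v)}$ replaces $\varphi$ by $\varphi(\,\cdot+v)$, and the relations are checked directly. The last part of (R4) holds by (\ref{marked}), and (R5) holds by Proposition 2(b). Moreover $\theta(b)$ acts on $\{1\}\times\{0\}\times W$ as left multiplication by the image of $b$ in $W$. Therefore
\begin{equation}
\ker\theta\subset R. \label{kernel}
\end{equation}

We do not claim that this action is faithful. The structure of $\Pi$ has to be derived from the relations.

\textbf{Proposition 7}. Consider a reduced quotient of $\Pi$ in which $p:=e_\alpha\neq\mathbf{0}$, while $e_\beta=\mathbf{0}$ for all letters $\beta$ of smaller rank than $\alpha$. Then the normal closure of $p(S)$ in this quotient belongs to $\mathcal{E}(G)$. If $\alpha$ has rank $0$, then moreover $\xi([r,\rho])$ is trivial on $p$ for all $r\in R$.

Proof. Put $A(v)=\{\beta\in\mathcal{A}:t^v\cdot p\not\perp e_\beta\}$. Then $A(0)=\{\alpha\}$, and no letter of smaller rank occurs. By (R2), we have $e_\pi\leq t^{-v'}\cdot e_{\pi(v')}$ for all $v'\in D$. So Proposition 5(a) gives
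\begin{equation}
t^v\cdot p\not\perp e_\pi\quad\Longrightarrow\quad\pi(v')\in A(v+v')\ \text{ for all }v'\in D. \label{cons}
\end{equation}
If $\beta\in A(v)$, the left side holds for some $\pi$ with $\pi(0)=\beta$. Hence the family is consistent, and Proposition 3 yields
\begin{equation}
t^v\cdot p\leq e_{\omega_\alpha(v)}\qquad(v\in\mathbb{Z}^2). \label{sees}
\end{equation}

By (\ref{cons}), $t^v\cdot p$ is orthogonal to all $e_\pi$ but one, and so it lies below the remaining one. If $\omega_\alpha(v)\neq\alpha$, then $t^v\cdot p\perp p$. If $\omega_\alpha(v)=\alpha$, then $t^{v}\cdot p\leq p$ and $t^{-v}\cdot p\leq p$ by Proposition 3(a), so $t^v\cdot p=p$ by Proposition 5(b). Thus conditions (i) and (ii) of Proposition 6 hold for the units $t^v$, with $\mathcal{F}=\{e_\pi:\pi\in\mathcal{P}\}$.

Let $U$ be generated by $t_1,t_2,\zeta$ and the $\xi_f$, and let $\Phi$ be its normal subgroup generated by all $\xi_f^{(v)}$ and $\zeta^{(v)}$. By (\ref{sees}), every relation $u\equiv u'$ on $e_{\omega_\alpha(v)}$ implies
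\[
u^{(v)}\equiv u'^{(v)}\ \text{ on }p .
\]
The units $\xi_f$ and $\zeta$ lie in $U^p$ by (R2). Let $V\subset U^p$ be generated by them and $U_p$. By (R3) and Proposition 3(b), for $f\in F_k$ we have $\xi_f^{(v)}\equiv\xi_f$ on $p$ if $\omega_\alpha(v)$ lies on $L_k$, and $\xi_f^{(v)}\equiv1$ on $p$ otherwise. Then (R4) and Proposition 3(c) show, by induction along the path in both directions, that every $\zeta^{(v)}$ lies in $V$. So $\Phi\subset V\subset U^p$.

Every element of $U$ lies in some coset $t^v\Phi$. Hence (i) and (ii) hold for all of $U$, and the germ group of $p$ is an extension of $\bar{\Phi}:=\Phi U_p/U_p=V/U_p$ with abelian quotient. By Proposition 6, it remains to show that $\bar{\Phi}\in\mathcal{E}(G)$.

The group $\bar{\Phi}$ is generated by the images of $\zeta$ and the $\xi_f$. By (R3) and (R4), it is trivial in rank $4$, finite in rank $3$, and cyclic in rank $2$. By (R5), it is virtually abelian in rank $1$.

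In rank $0$ we have $\omega_\alpha=\omega$. Let $\bar{\xi}:F\to\bar{\Phi}$ be induced by $\xi$. By (R4) and induction on $n$, the image of $\zeta^{(z_n)}$ is $\bar{\xi}(b_n\rho b_n^{-1})$. In particular $\bar{\xi}$ is onto. If $\omega(z_n)$ is marked, this image also equals $\bar{\xi}(\rho)$. So by (\ref{marked}), every element of $\bar{\xi}(R)$ commutes with $\bar{\xi}(\rho)$, which is the last assertion of the proposition.

Let $F^\rho$ be the normal closure of $\rho$ in $F$. It contains $F_1$, so it has finite index. Since $R$ is normal, $\bar{\xi}(R)$ centralizes $\bar{\xi}(F^\rho)$. Thus $\bar{\xi}(F^\rho)$ is a central extension of a quotient of $F^\rho/(F^\rho\cap R)\cong W$, and $\bar{\Phi}\in\mathcal{E}(G)$. $\square$

\textbf{Theorem 1}. The finitely presented group $\Pi$ belongs to $\mathcal{E}(G)$.

Proof. List the letters as $\alpha_1,\dots,\alpha_n$ in order of nondecreasing rank, and put $\Pi_0=\Pi/Z(\Delta)$. Obtain $\Pi_j$ from $\Pi_{j-1}$ by factoring out first the normal closure of $e_{\alpha_j}(S)$, and then the center of the image of $\Delta$. Each $\Pi_j$ is reduced by Proposition 4(c). By Proposition 7, the kernel of $\Pi_{j-1}\to\Pi_j$ belongs to $\mathcal{E}(G)$. (It is trivial if $e_{\alpha_j}$ already vanishes in $\Pi_{j-1}$.)

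In $\Pi_n$ we have $\mathbf{1}=\sum_\alpha e_\alpha=\mathbf{0}$, so the image of $S$ is trivial. By Proposition 4(b), so is the image of $\Delta$. Hence $\Pi_n$ is abelian. $\square$

\section{Embedding theorems}

It remains to find $G$ inside $\Pi$.

\textbf{Theorem 2}. Every recursively presented group $G$ embeds in a finitely presented group having a finite subnormal series in which each factor is abelian, locally finite, or a section of $\bigoplus_{\mathbb{N}}G$.

Proof. By Theorem 1, it suffices to embed $G$ in $\Pi$. Let $r\in R$, and work first in $\Pi_0=\Pi/Z(\Delta)$. There $e_\ast\neq\mathbf{0}$, because the action constructed above shows that $e_\ast(S)$ is nonabelian in $\Pi$. By (R6), we have $\theta(b)\equiv\xi(b)$ on $e_\ast$ and $\theta(b)\equiv1$ on $\overline{e_\ast}$ for all $b\in F$. By Proposition 7, the unit $\theta([r,\rho])$ is therefore trivial on both $e_\ast$ and $\overline{e_\ast}$. So it commutes with $S$, and it is trivial in $\Pi_0$.

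Now return to $\Pi$ and put $Q=\theta(F^\rho)$, where $F^\rho$ is the normal closure of $\rho$ in $F$. Since $R$ is normal, we have shown that $[\theta(r),q]\in Z(\Delta)$ for all $r\in R$ and $q\in Q$. By (\ref{comm}), the map $q\mapsto[\theta(r),q]$ is a homomorphism to an abelian group. So $\theta(R)$ centralizes $[Q,Q]$.

By (\ref{kernel}), there is an epimorphism $\theta(F)\to W$ with kernel $\theta(R)$. It maps $Q$ onto $W$ by Proposition 2(a). Hence
\[
[Q,Q]\longrightarrow[W,W]
\]
is a central extension. Restricting it to $G_2\subset[W,W]$ and applying Proposition 1, we get an embedding of $G$ in $[Q,Q]\subset\Pi$. $\square$

\textbf{Corollary 1}. A finitely generated group embeds in a finitely presented elementary amenable group if and only if it is elementary amenable and recursively presented.

Proof. Both conditions pass to finitely generated subgroups, so they are necessary. Conversely, if $G$ is elementary amenable, then so is every group in $\mathcal{E}(G)$. $\square$

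\textbf{Remark}. The same proof applies to any class that contains the finite and the abelian groups and is closed under subgroups, quotients, extensions and directed unions. Examples are the amenable groups and the groups without nonabelian free subgroups.

\textbf{Corollary 2}. For each $n\geq1$ there is a finitely presented group, having a finite subnormal series with abelian or locally finite factors, which contains

(a) every countable abelian group,

(b) every countable locally finite group, and

(c) every recursively presented solvable group of derived length at most $n$.

Proof. Every countable abelian group embeds in $\bigoplus_{\mathbb{N}}(\mathbb{Q}\oplus\mathbb{Q}/\mathbb{Z})$. Every countable locally finite group embeds in Hall's universal group \cite{Hall}, which is an effectively given direct limit of finite symmetric groups. For (c), enumerate all recursively enumerable presentations on a countable set of generators, impose on each the law of solvability of length $n$, and form the direct sum of the resulting groups. These three groups are recursively presented. If $G$ is their direct product, every section of $\bigoplus_{\mathbb{N}}G$ has a finite series with abelian or locally finite factors. Apply Theorem 2. $\square$

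The locally finite factors enter our proof through the finitary symmetric groups in Proposition 6. We do not know whether they can be avoided when $G$ is solvable.

\end{document}
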